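\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Sym}{\mathrm{Sym}}

\title{Realising recursively enumerable sets as mapping degree sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The set $D(M,N)$ of degrees of maps between two closed oriented manifolds contains zero and is known to be recursively enumerable. We prove the following converse statements:
\begin{itemize}
\item[(i)] For each $n\ge4$, there is an $n$-manifold $N$ such that every recursively enumerable set of integers containing $0$ equals $D(M,N)$ for some $M$.
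\item[(ii)] In dimension $110$, the same holds with $M$ and $N$ simply connected.
\item[(iii)] Every recursively enumerable set of integers has the same square-free elements as $D(M,N)$ for some $3$-manifolds $M,N$.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manifolds in this paper are closed, connected and oriented unless otherwise indicated, and those that we construct are smooth. The mapping degree set of two $n$-manifolds $M$ and $N$ is
\[
D(M,N)=\{\deg(f)\ |\ f\colon M\to N\}\subseteq\Z.
\]
Neofytidis, Wang and Wang posed the following realisation problem.

\begin{prob}[{\cite[Problem 1.1]{NWW}}]\label{problem}
Which sets $A\subseteq\Z$ with $0\in A$ are of the form $D(M,N)$?
\end{prob}

They showed by a counting argument that some infinite sets are not of this form, and they realised finite arithmetic progressions and certain finite geometric progressions. Costoya, Mu\~noz and Viruel \cite{CMV} then realised all finite sets containing zero by $3$-manifolds. Neofytidis, Sun, Tian, Wang and Wang \cite{NSTWW1,NSTWW2} extended this to each dimension $n\ge3$; see \cite{Ne} for a survey.

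Much less was known about infinite sets. On the negative side, L\"oh and Uschold \cite[Proposition A.1]{LU} proved that $D(M,N)$ is always \emph{recursively enumerable}, that is, its elements can be listed by an algorithm. On the positive side, Costoya, Mu\~noz, Valverde-Morales and Viruel \cite{CMVV} recently realised the additive submonoids of $\Z$, their iterated sums and products, and the products of these with finite sets containing zero. Even the case of infinite arithmetic progressions is left partly open there.

Our first result solves Problem \ref{problem}: the obstruction of L\"oh and Uschold is the only one.

\begin{thm}\label{main1}
Let $n\ge4$. A set $A\subseteq\Z$ equals $D(M,N)$ for some $n$-manifolds $M,N$ if and only if $A$ contains $0$ and is recursively enumerable.
\end{thm}

We will deduce this from Theorem \ref{universal}, in which the target $N$ depends only on $n$. As a special case we obtain affirmative answers to \cite[Problems 1.6 and 1.8]{NWW}:

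\begin{cor}
Together with $0$, every arithmetic or geometric progression of integers, finite or infinite, is a mapping degree set in each dimension $n\ge4$.
\end{cor}

The fundamental group is essential in the proof of Theorem \ref{main1}. This raises the next question, suggested in \cite[Remark 1.10]{NWW}.

\begin{prob}\label{problemsc}
Which sets are mapping degree sets of simply connected manifolds?
\end{prob}

A rational version for finite sets is treated in \cite{CMV}. We show that Problem \ref{problemsc} has the same answer as Problem \ref{problem}.

\begin{thm}\label{main2}
A set $A\subseteq\Z$ equals $D(M,N)$ for some simply connected manifolds $M,N$ if and only if $A$ contains $0$ and is recursively enumerable.
\end{thm}

Theorem \ref{main1} fails for $n\le2$, where only $\Z$ and symmetric intervals occur \cite[Example 1.5]{NWW}. In the one remaining dimension we prove a weaker statement. Square-free integers are understood to be non-zero and of either sign.

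\begin{thm}\label{main3}
For every recursively enumerable set $A\subseteq\Z$, there are $3$-manifolds $M,N$ such that $A$ and $D(M,N)$ have the same square-free elements. In particular, there are $3$-manifolds $M,N$ for which no algorithm decides membership in $D(M,N)$.
\end{thm}

\noindent{\bf Ideas of the proofs:} A recursively enumerable set can be described by a system of quadratic equations in which one variable is set equal to $1$. In each proof we build the equations into the domain, and the difficulty is to keep that variable from being rescaled.

(i) For Theorem \ref{main1}, the equations become relations in a nilpotent group. The target is a connected sum, which forces the relevant homomorphisms to be surjective, and surjectivity prevents rescaling. Diophantine encodings in nilpotent groups go back to Roman'kov \cite{Ro}; see also \cite{DLS}. Connected sums are used to intersect degree sets in \cite{NWW,CMV}. We control signs by combining M\"ullner's mapping tori \cite{Mu} with the Hilbert--Waring theorem, an idea from \cite{CMVV}.

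(ii) For Theorem \ref{main2}, the equations become relations among Whitehead products, as in \cite{CKMVW}. The target is made rigid by a relation in the style of Arkowitz and Lupton \cite{AL}. However, its minimal model keeps a grading with weights of both signs, and this produces maps of unbounded degree from another manifold.

(iii) For Theorem \ref{main3}, the equations become cup products, and the degree is adjusted by Dehn surgeries that preserve the cohomology ring, of the kind studied in \cite{CGO}.

\begin{rem}
We do not know whether Theorem \ref{main1} holds for $n=3$. We also do not characterise the self-mapping degree sets $D(M,M)$; for that problem see \cite{NSTWW1}.
\end{rem}

\section{Recursively enumerable sets and quadratic equations}

The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma} states that, for every recursively enumerable $A\subseteq\Z$, there is a polynomial $P$ with integer coefficients such that
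\[
A=\{y\in\Z\ |\ P(y,z)=0\ \text{for some}\ z\in\Z^l\}.
\]
We need it in the following form. Let $\cQ$ be a finite set of quadratic forms $q=\sum_{i,j=0}^kq_{ij}x_ix_j$ with $q_{ij}\in\Z$. A \emph{solution} of $\cQ$ is a vector $x\in\Z^{k+1}$ such that $x_0=1$ and $q(x)=0$ for all $q\in\cQ$.

\begin{lem}\label{l:quadratic}
Let $p\in\Z[x_1,\dots,x_s]$ and let $A\subseteq p(\Z^s)$ be recursively enumerable. Then there are $k\ge s$ and $\cQ$ as above such that
\[
A=\{p(x_1,\dots,x_s)\ |\ x\ \text{is a solution of}\ \cQ\}.
\]
\end{lem}

\begin{proof}
Start from the equation $P(p(x_1,\dots,x_s),z)=0$. Introduce a new variable for each monomial of degree at least two which divides a monomial of this equation, and define it as a product of two earlier variables. The original equation becomes linear. Finally, use $x_0$ to make every equation homogeneous of degree two.
\end{proof}

We will also use the Hilbert--Waring theorem \cite{Hi}: for each $c\ge1$ there is an $s$ such that every non-negative integer is a sum of $s$ $c$-th powers of non-negative integers.

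\section{Realisability in dimensions at least four}

Fix $n\ge4$. This section is devoted to the following result.

\begin{thm}\label{universal}
There are aspherical $n$-manifolds $E$ and $F$ such that every recursively enumerable set $A\subseteq\Z$ with $0\in A$ equals $D(M,E\#F)$ for some $n$-manifold $M$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main1} from Theorem \ref{universal}]
The conditions are sufficient by Theorem \ref{universal}. They are necessary because of the constant map and \cite[Proposition A.1]{LU}.
\end{proof}

Let $P$ be an aspherical $n$-manifold, $G$ a group and $\alpha\in H_n(G;\Z)$. The \emph{degree on $\alpha$} of a homomorphism $\varphi\colon G\to\pi_1(P)$ is the integer $d$ with $\varphi_*\alpha=d[P]$. When $G$ is the fundamental group of an aspherical $n$-manifold, we take its fundamental class as $\alpha$. If $d\ne0$, the image of $\varphi$ has finite index. By comparing Hirsch lengths, it follows that a map of non-zero degree between aspherical $n$-manifolds with polycyclic fundamental groups is $\pi_1$-injective.

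\medskip

We first define $E$. Let $V=u\Z[u]/(u^n)$, the free abelian group with basis $u,u^2,\dots,u^{n-1}$, and let $t$ act on $V$ as multiplication by $1+u$. Let $E$ be the corresponding $T^{n-1}$-bundle over the circle. Its fundamental group $\Gamma_E=V\rtimes\langle t\rangle$ is nilpotent, with abelianisation $(V/uV)\oplus\langle t\rangle\cong\Z^2$.

\begin{lem}\label{l:E}\
\begin{itemize}
\item[(i)] Every abelian subgroup of $\Gamma_E$ of rank at least three lies in $V$.
\item[(ii)] Let $\varphi$ be an endomorphism of $\Gamma_E$ with $\varphi(V)\subseteq V$, $\varphi(t)\in Vt^a$ and $\varphi(u)\equiv bu\bmod u^2$. Then $\deg(\varphi)=a^{1+(n-1)(n-2)/2}\,b^{n-1}$.
\end{itemize}
\end{lem}

\begin{proof}
For $m\ne0$, the kernel of $t^m-1=mu+\cdots$ on $V$ is $\Z u^{n-1}$. So the centraliser of an element outside $V$ has Hirsch length at most two, which gives (i). For (ii), we have $\deg(\varphi)=a\det(\varphi|_V)$, and $\varphi(u^i)=(t^a-1)^{i-1}\varphi(u)\equiv a^{i-1}bu^i\bmod u^{i+1}$.
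\end{proof}

The next proposition is the main step. It realises a given set, up to sign, by degrees of surjections.

\begin{prop}\label{p:E}
Let $A$ be a recursively enumerable set of positive integers. There are a finitely generated nilpotent group $G_A$ and homomorphisms $j_1,\dots,j_s\colon\Gamma_E\to G_A$ such that the class $\alpha_A=\sum_i(j_i)_*[E]$ has the following properties:
\begin{itemize}
\item[(i)] Each $d\in A$ is the degree on $\alpha_A$ of a surjection $G_A\to\Gamma_E$.
\item[(ii)] If a surjection $G_A\to\Gamma_E$ has degree $d\ne0$ on $\alpha_A$, then $|d|\in A$.
\end{itemize}
\end{prop}

\begin{proof}
For large $s$, the polynomial $p=x_1^{n-1}+\cdots+x_s^{n-1}$ represents all positive integers. Let $k$ and $\cQ$ be given by Lemma \ref{l:quadratic}. Let $\Lambda=\Z[t_0^{\pm1},\dots,t_k^{\pm1}]$ be the group ring of $\Z^{k+1}$, and put $u_i=t_i-1$ and $I=(u_0,\dots,u_k)$. Define $W$ to be the $\Lambda/I^{n-1}$-module with generators $w_0,\dots,w_k,y_0,\dots,y_k$ and relations
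\begin{equation}\label{eq.relations}
u_iw_j=u_jw_i,\qquad u_0y_i=u_i^2w_i,\qquad u_0^{n-3}\sum_{i,j}q_{ij}u_iw_j=0\quad(q\in\cQ).
\end{equation}
The group $G_A=W\rtimes\Z^{k+1}$ is finitely generated and nilpotent. For $1\le i\le s$, define $j_i$ by $t\mapsto t_0$ and $u^l\mapsto u_0^{l-1}w_i$.

(i) Let $x$ be a solution of $\cQ$. Set
\[
\varphi(t_i)=t^{x_i},\qquad\varphi(w_i)=t^{x_i}-1\in V,\qquad\varphi(y_i)=\frac{t^{x_i}-1}{t-1}\,(t^{x_i}-1)^2\in V,
\]
where the quotient is taken in $\Z[t^{\pm1}]$. The first two families of relations in (\ref{eq.relations}) are respected because $x_0=1$. The left side of the third is sent to $q(x)u^{n-1}=0$. Thus $\varphi$ is a homomorphism $G_A\to\Gamma_E$. It is onto, since $\varphi(t_0)=t$ and $\varphi(w_0)=u$. By Lemma \ref{l:E}(ii), $\varphi j_i$ has degree $x_i^{n-1}$, so $\varphi$ has degree $p(x)$ on $\alpha_A$.

(ii) Let $\varphi$ be a surjection of degree $d\ne0$. Some $\varphi j_i$ has non-zero degree and is therefore injective. So the abelian group $\varphi(W)$ has rank at least $n-1\ge3$, and $\varphi(W)\subseteq V$ by Lemma \ref{l:E}(i). Write
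\[
\varphi(t_i)=v_it^{m_i},\qquad v_i\equiv e_iu,\qquad\varphi(w_i)\equiv b_iu\pmod{u^2}.
\]
Lemma \ref{l:E}(ii) gives
\begin{equation}\label{eq.degree}
d=m_0^{1+(n-1)(n-2)/2}\,(b_1^{n-1}+\cdots+b_s^{n-1}),
\end{equation}
so $m_0\ne0$. Under $\varphi$, multiplication by $u_i$ becomes multiplication by $t^{m_i}-1=m_iu+\cdots$. We compare lowest terms in (\ref{eq.relations}), noting that $u^3\ne0$ in $V$. The second relation shows that $\varphi(y_i)\equiv c_iu^2\bmod u^3$ for some integer $c_i$, and we obtain
\begin{equation}\label{eq.lowest}
m_ib_j=m_jb_i,\qquad m_0c_i=m_i^2b_i,\qquad\sum_{i,j}q_{ij}m_ib_j=0.
\end{equation}
Similarly, since $t_i$ and $t_j$ commute, $m_ie_j=m_je_i$.

Now we use surjectivity. The vector $m=(m_0,\dots,m_k)$ is primitive, so $(e_0,\dots,e_k)=\epsilon m$ for some $\epsilon\in\Z$. Both $\varphi(y_i)$ and $\varphi(IW)$ lie in $uV$. Hence the image of $G_A$ in the abelianisation $\Z^2$ of $\Gamma_E$ is generated by $(\epsilon,1)$ and the $(b_i,0)$, and so $b=(b_0,\dots,b_k)$ is primitive too. The first equation in (\ref{eq.lowest}) gives $b=\pm m$. The second then says that $m_0$ divides every $m_i^3$, so $m_0=\pm1$. By the third, $x=m/m_0$ is a solution of $\cQ$. Finally, (\ref{eq.degree}) gives $d=\pm p(x)$, where $p(x)\in A$.
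\end{proof}

The summand $F$ will remove the ambiguity of sign. It is the mapping torus of an automorphism $\beta$ of a nilmanifold with fundamental group $L$, so that $\Gamma_F=\pi_1(F)=L\rtimes_\beta\langle t\rangle$. We distinguish two cases.
\begin{itemize}
\item If $n$ is odd, let $r=n-1$ and $L=\Z^r$, and let $\beta=B$ be the companion matrix of $X^r-X+1$. This is M\"ullner's example \cite{Mu}.
\item If $n$ is even, let $r=n-2$ and $L=\Z^r\times\Z$, with product
\[
(x,z)(x',z')=(x+x',\,z+z'+x_1x_2'-x_2x_1').
\]
Let $\beta(x,z)=(Bx,-z)$, where $B=\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)\oplus J$ and $J$ is a sum of $(r-2)/2$ copies of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
\end{itemize}
In both cases $\beta$ preserves orientation, $|\det B|=1$, and $1$ is not an eigenvalue of $B$. Moreover, the spectrum of $B$ is not invariant under inversion, so $B$ has spectral radius greater than one. Consequently $b_1(F)=1$ and $\Gamma_F$ is not virtually nilpotent. Since $\Gamma_E$ is nilpotent and $b_1(E)=2$, we obtain
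\begin{equation}\label{eq.cross}
D(E,F)=D(F,E)=\{0\}.
\end{equation}

The odd-dimensional case of the next result is essentially contained in \cite{CMVV}.

\begin{prop}\label{p:F}
There are a polycyclic group $G_F$ and homomorphisms $j_0',\dots,j_s'\colon\Gamma_F\to G_F$ such that the class $\alpha_F=\sum_i(j_i')_*[F]$ has the following properties:
\begin{itemize}
\item[(i)] Each $d\ge1$ is the degree on $\alpha_F$ of a surjection $G_F\to\Gamma_F$.
\item[(ii)] Every homomorphism $G_F\to\Gamma_F$ has non-negative degree on $\alpha_F$.
\end{itemize}
\end{prop}

\begin{proof}
For $m\in\Z$, let $\delta_m$ be the endomorphism of $L$ given by $x\mapsto mx$ if $n$ is odd, and by $(x,z)\mapsto(mx,m^2z)$ if $n$ is even. It commutes with $\beta$, and extends to an endomorphism of $\Gamma_F$ which fixes $t$ and has degree $m^c$, where $c=2\lfloor n/2\rfloor$. Choose $s$ as in the Hilbert--Waring theorem for the exponent $c$. Let $L'$ be the largest nilpotent quotient of class at most two of the free product of $s+1$ copies of $L$. Put $G_F=L'\rtimes\langle t\rangle$, with $t$ acting by $\beta$ on each copy, and let $j_i'$ be induced by the $i$-th copy.

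(i) Write $d=1+m_1^c+\cdots+m_s^c$. Take the identity on $t$ and on the $0$-th copy of $L$, and $\delta_{m_i}$ on the $i$-th copy.

(ii) It suffices to show that an endomorphism $\varphi$ of $\Gamma_F$ of non-zero degree has positive degree. As $b_1(F)=1$, we have $\varphi(L)\subseteq L$; say $\varphi(t)\in Lt^a$. Let $g$ be the induced automorphism of the real Lie algebra of $L$, and $\bar g$ the induced automorphism of its abelianisation $\R^r$. Then $\deg(\varphi)=a\det g$ and $\bar gB\bar g^{-1}=B^a$. Hence $B$ is similar to $B^{a^2}$, and the spectral radius forces $a=\pm1$. Since $B$ is not similar to $B^{-1}$, we get $a=1$.

An invertible real matrix which commutes with a real matrix without real eigenvalues has positive determinant, because its real eigenvalues have even multiplicity. If $n$ is odd, $X^r-X+1$ has no real root, so $\det g>0$. If $n$ is even, the two blocks of $B$ have no common eigenvalue, so $\bar g=g_1\oplus g_2$ with $g_2$ commuting with $J$. On the commutator line, $g$ acts by $\det g_1$. Thus $\det g=(\det g_1)^2\det g_2>0$.
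\end{proof}

From now on let $N=E\#F$ and $\Gamma=\pi_1(N)=\Gamma_E*\Gamma_F$. The classifying space of $\Gamma$ is $E\vee F$, and $[N]$ maps to $[E]+[F]\in H_n(\Gamma;\Z)=\Z[E]\oplus\Z[F]$.

\begin{lem}\label{l:free}\
\begin{itemize}
\item[(i)] A solvable subgroup of $\Gamma$ is cyclic or conjugate into $\Gamma_E$ or $\Gamma_F$.
\item[(ii)] If two subgroups commute elementwise and generate a subgroup of finite index in $\Gamma$, then one of them is trivial.
\item[(iii)] If two subgroups, each conjugate into a factor, generate a subgroup $H$ of finite index in $\Gamma$, then $H=\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
By the Kurosh subgroup theorem, a subgroup which is neither cyclic nor conjugate into a factor is a free product of two non-trivial torsion-free groups. It therefore has trivial centre and contains a non-abelian free group. This proves (i), and shows that centralisers of non-trivial elements are solvable. If both subgroups in (ii) were non-trivial, they would both be solvable, and $\Gamma$ would be virtually solvable. This proves (ii).

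For (iii), join $E$ to $F$ by an interval. The cover corresponding to $H$ is a connected graph of spaces with $[\Gamma:H]$ edges. So $H$ is the free product of the vertex groups, which are all non-trivial, and the fundamental group of the graph. Each of the two given subgroups is conjugate in $H$ into a vertex group, so $H$ is normally generated by at most two vertex groups. Hence the graph is a tree with at most two vertices, and $[\Gamma:H]=1$.
\end{proof}

The last ingredient is a variant of a gluing lemma of Rong and Wang \cite{RW}.

\begin{lem}\label{l:lift}
Let $M$ be a smooth $n$-manifold. If a $\pi_1$-surjective map $g\colon M\to E\vee F$ satisfies $g_*[M]=d([E]+[F])$, then $d\in D(M,N)$.
\end{lem}

\begin{proof}
Replace $E\vee F$ by the homotopy equivalent space $Y$ obtained from $N$ by attaching an $n$-cell along the connecting sphere. The pair $(Y,N)$ is $(n-1)$-connected, $\pi_n(Y,N)\cong\Z\Gamma$, and the Hurewicz map to $H_n(Y,N)\cong\Z$ is the augmentation. The only obstruction to deforming $g$ into $N$ lies in $H^n(M;g^*\Z\Gamma)$. By Poincar\'e duality and $\pi_1$-surjectivity, the augmentation maps this group isomorphically onto $H^n(M;\Z)=\Z$. So the obstruction is the image of $g_*[M]$ in $H_n(Y,N)$. This image is zero, because $g_*[M]$ comes from $d[N]$. The resulting map $M\to N$ has degree $d$.
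\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{universal}]
Let $A_\pm=\{d>0\ |\ \pm d\in A\}$. Put
\[
\Pi_\pm=G_{A_\pm}*G_F,\qquad\alpha_\pm=\alpha_{A_\pm}+\alpha_F\in H_n(\Pi_\pm;\Z),\qquad\Pi=\Pi_+\times\Pi_-,
\]
and let $\alpha=\alpha_+-\alpha_-\in H_n(\Pi;\Z)$. The group $\Pi$ is finitely presented, and $\alpha$ is represented by a map to $B\Pi$ from a disjoint union of copies of $\pm E$ and $\pm F$. Since $n\ge4$, surgeries on $0$-spheres and circles turn this into a map $M\to B\Pi$ from a connected manifold, which is an isomorphism on $\pi_1$ and still represents $\alpha$. We show that $D(M,N)=A$.

Let $d\in A_\pm$. Propositions \ref{p:E}(i) and \ref{p:F}(i) give surjections $G_{A_\pm}\to\Gamma_E$ and $G_F\to\Gamma_F$ of degree $d$. Their free product, composed with the projection $\Pi\to\Pi_\pm$, sends $\alpha$ to $\pm d([E]+[F])$. By Lemma \ref{l:lift}, $\pm d\in D(M,N)$. Thus $A\subseteq D(M,N)$.

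Conversely, let $f\colon M\to N$ have non-zero degree, and let $\varphi=f_*\colon\Pi\to\Gamma$. The image of $\varphi$ has finite index, so by Lemma \ref{l:free}(ii) it is trivial on one factor $\Pi_\mp$. For the other factor, this gives
\[
\varphi_*\alpha_{A_\pm}+\varphi_*\alpha_F=d([E]+[F]),\qquad\text{where}\ d=\pm\deg(f).
\]
By Lemma \ref{l:free}(i), each of $\varphi(G_{A_\pm})$ and $\varphi(G_F)$ is cyclic or conjugate into a factor of $\Gamma$. Conjugation acts trivially on homology, and $H_n(\Z;\Z)=0$. Hence (\ref{eq.cross}) and Proposition \ref{p:F}(ii) show that $\varphi_*\alpha_{A_\pm}$ is a multiple of $[E]$, and that $\varphi_*\alpha_F$ is a non-negative multiple of $[F]$. It follows that $d>0$, that $\varphi(G_{A_\pm})$ is conjugate into $\Gamma_E$, and that $\varphi(G_F)$ is conjugate into $\Gamma_F$.

By Lemma \ref{l:free}(iii), $\varphi$ is surjective. The retraction $\Gamma\to\Gamma_E$ kills $\varphi(G_F)$, so its composition with $\varphi$ restricts to a surjection $G_{A_\pm}\to\Gamma_E$ of degree $d$. Proposition \ref{p:E}(ii) gives $d\in A_\pm$, that is, $\deg(f)\in A$.
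\end{proof}

\section{Realisability for simply connected manifolds}

Together with \cite[Proposition A.1]{LU}, the following result implies Theorem \ref{main2}.

\begin{thm}\label{universalsc}
There is a simply connected $110$-manifold $N$ such that every recursively enumerable set $A\subseteq\Z$ with $0\in A$ equals $D(M,N)$ for some simply connected $M$.
\end{thm}

In this section cohomology has rational coefficients. We refer to \cite{FHT} for minimal models, and begin by writing down that of $N$.

Let $U$ be a rational vector space in degree two, with basis $x_1,\dots,x_6$ and the inner product $(\ ,\ )$ for which this basis is orthonormal. Let $R\subset\Sym^2U$ be the $20$-dimensional subspace spanned by the $x_ix_j$ and $x_i^2-x_j^2$ with $i\ne j$. Let $\cB=\Lambda(U\oplus\hat R)$, where $\hat R$ lies in degree three and the differential maps it isomorphically onto $R$.

The ideal generated by $R$ contains all cubic monomials. So the pure algebra $\cB$ is elliptic, and $H^*(\cB)$ satisfies Poincar\'e duality in dimension $3\cdot20-6=54$ \cite[\S\S32, 38]{FHT}. With $c=[x_1^2]$, we have $H^4(\cB)=\Q c$, $cU=0$, and $xx'=(x,x')c$ for $x,x'\in U$. Let $e_0$ generate the one-dimensional space $H^{50}(\cB)$, so that $ce_0\ne0$.

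\begin{lem}\label{l:B}
If an endomorphism of $\cB$ is invertible on $U$, then it acts by $c\mapsto\mu c$ and $e_0\mapsto\mu^{16}e_0$ for some $\mu\ne0$.
\end{lem}

\begin{proof}
Let $g$ be its action on $U$. Then $(gx,gx')=\mu(x,x')$, so $(\det g)^2=\mu^6$. Adjoining generators of degree one which kill $U$ produces an algebra quasi-isomorphic to $(\Lambda\hat R,0)$. The top corner of the associated spectral sequence gives a natural isomorphism $H^{54}(\cB)\otimes\Lambda^6U\cong\Lambda^{20}R$. Now $\det(g|_R)=\det(\Sym^2g)/\mu=(\det g)^7/\mu$. So $ce_0$ is multiplied by $(\det g)^6/\mu=\mu^{17}$.
\end{proof}

Give $U$ weight $2$ and $\hat R$ weight $4$. By Lemma \ref{l:B}, we may represent $c$ and $e_0$ by cocycles of weights $4$ and $64$. Define
\[
\cN=\cB\otimes\Lambda(v,v',w,z),\qquad|v|=|w|=2,\qquad dv=dw=0,
\]
\[
dv'=v^3,\qquad dz=w^{27}+cw^{25}+e,\qquad\text{where}\ e=e_0v^2.
\]
The generators have degree at most $|z|=53$. The cohomology is a free module over $H^*(\cB)[v]/(v^3)$ with basis $1,w,\dots,w^{26}$, and satisfies Poincar\'e duality in dimension $54+4+52=110$. Since $c^2=e^2=0$, the class
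\[
\omega=w^{55}=w(cw^{25}+e)^2=2cew^{26}
\]
is non-zero. Note also that every non-zero class in $H^2=U\oplus\Q v\oplus\Q w$ has non-zero square.

By the Sullivan--Barge theorem \cite{Su,Ba}, a simply connected minimal model with Poincar\'e duality in a dimension $n\ge5$ not divisible by four is the model of a simply connected smooth $n$-manifold. Let $N$ be such a manifold for $\cN$, and put $\kappa=\langle\omega,[N]\rangle\ne0$.

\begin{lem}\label{l:rigid}
Suppose that an endomorphism of $\cN$ induces a map $h^*$ which is injective on $H^2(N)$ and maps a lattice of $H^2(N)$ into itself. Then $h^*w=w$, $h^*v=\pm v$, and $h^*$ restricts to an isometry of $U$. In particular, $h^*\omega=\omega$ and $h^*$ is an automorphism of $H^*(N)$.
\end{lem}

\begin{proof}
The classes in $H^2(N)$ with zero cube form the set $U\cup\Q v$. Hence $h^*U=U$, $h^*v=kv$ and $h^*w=\lambda w+b$, with $b\in U\oplus\Q v$. The numbers $k$ and $\lambda$ are rational eigenvalues of a non-singular integer matrix, so they are non-zero integers. The endomorphism preserves $\cB$, since $\cN^3=\hat R$. By Lemma \ref{l:B} and the relation $dz$, we have
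\[
(\lambda w+b)^{27}+\mu c(\lambda w+b)^{25}+\mu^{16}k^2e=\lambda^{27}(w^{27}+cw^{25}+e)
\]
as polynomials in $w$ over $H^*(\cB)[v]/(v^3)$. The coefficients of $w^{26}$, $w^{25}$ and $1$ give in turn $b=0$, $\mu=\lambda^2$ and $\lambda^5k^2=1$. So $\lambda=\mu=1$ and $k=\pm1$.
\end{proof}

Although $D(N,N)=\{0,1\}$ by this lemma, $N$ is dominated by a product with a circle:

\begin{lem}\label{l:loop}
There are a $109$-manifold $Z$ and a map $\Psi\colon Z\times S^1\to N$ of degree $\ell>0$.
\end{lem}

\begin{proof}
Give $v,v',w,z$ the weights $-5,-15,2,54$. The differential preserves weights. Multiplication by the weight is thus a derivation $\theta$ of $\cN$ which commutes with $d$, and $\theta(\omega)=110\,\omega$.

Let $T$ be the space of generators of $\cN$. The free loop space $LN$ has the model $\cN\otimes\Lambda(sT)$, where $s$ is a derivation of degree $-1$ which anticommutes with the differential. The evaluation map $LN\times S^1\to N$ is modelled by $a\mapsto a\pm s(a)\times[S^1]^*$; see \cite{VS} and \cite[Chapter 5]{FOT}. The subcomplex $\cN\otimes sT$ is a direct summand. The map $\iota(a\cdot sy)=(-1)^{|a|}a\,\theta(y)$ from this subcomplex to $\cN$ anticommutes with the differentials and satisfies $\iota\circ s=\theta$. Since $[\theta(\omega)]\ne0$, we conclude that $[s\omega]\ne0$ in $H^{109}(LN)$.

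By Thom's theorem \cite{Th}, a multiple of each rational homology class is represented by a manifold, which may be taken connected because $LN$ is. So there is a map $Z\to LN$ on which $[s\omega]$ is non-zero. Its adjoint $\Psi$ has non-zero degree, and we orient $Z$ so that the degree is positive.
\end{proof}

Let $g=\Psi|_{Z\times\{1\}}$. Glue $Z\times S^1$ to $N$ along $g$, and attach a disc along $\{\mathrm{pt}\}\times S^1$. The result is a simply connected finite complex $X'$. For $m\in\Z$, precomposing $\Psi$ with the $m$-th power map of $S^1$ defines a retraction $\Psi_m\colon X'\to N$, which has degree $m\ell$ on $Z\times S^1$. The next lemma says that the degree on $Z\times S^1$ can be read off from $\pi_2(X')=H_2(X';\Z)$.

\begin{lem}\label{l:sigma}
There are $\sigma\in\pi_2(X')$ and $\delta\in\pi_2(N)$ with $(\Psi_m)_*\sigma=m\delta$ for all $m$, and with the following property. Let $\psi\colon H^*(N)\to H^*(X')$ be a graded ring homomorphism whose composition with the restriction to $N$ is the identity. If $\langle\psi(x_1),\sigma\rangle=m\langle x_1,\delta\rangle$, then $\langle\psi(\omega),[Z\times S^1]\rangle=m\ell\kappa$.
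\end{lem}

\begin{proof}
Given any such $\psi$ and a class $a$ of even degree, the pull-back of $\psi(a)$ to $Z\times S^1$ has the form $g^*a\times1+\vartheta(a)\times[S^1]^*$. Define $\Theta(a)\in H^{|a|}(N)$ by
\[
\langle\Theta(a)b,[N]\rangle=\langle\vartheta(a)\,g^*b,[Z]\rangle\qquad\text{for all}\ b\in H^{110-|a|}(N).
\]
Since $\vartheta(aa')=\vartheta(a)g^*a'+g^*a\,\vartheta(a')$, the map $\Theta$ is a derivation of the even cohomology of $N$.

From $x_1^3=v^3=0$ we get $c\,\Theta(x_1)=v^2\Theta(v)=0$, so $\Theta(x_1)\in U$ and $\Theta(v)\in\Q v$. Put $\rho=(x_1,\Theta(x_1))$, so that $\Theta(c)=2\rho c$. Write $\Theta(w)=\lambda w+b$ with $b\in U\oplus\Q v$. As $ve=0$, we have $v(w^{27}+cw^{25})=0$. Applying $\Theta$ to this relation gives
\[
v\bigl(27bw^{26}+2(\rho-\lambda)cw^{25}+25cbw^{24}\bigr)=0.
\]
Hence $b=0$ and $\lambda=\rho$, and therefore $\Theta(\omega)=55\rho\,\omega$.

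Fix $b_1\in H^{108}(N)$ with $\langle xb_1,[N]\rangle=(x_1,x)$ for all $x\in U$. Then $\rho=\langle\vartheta(x_1)g^*b_1,[Z]\rangle$. Choose $\zeta\in H_1(Z;\Z)$ representing a non-zero multiple of $g^*b_1\cap[Z]$, and put $\sigma=\zeta\times[S^1]$ and $\delta=(\Psi_1)_*\sigma$. Then $(\Psi_m)_*\sigma=m\delta$, and
\[
\langle\psi(\omega),[Z\times S^1]\rangle=\pm\langle\Theta(\omega),[N]\rangle=\pm55\kappa\rho=C\langle\psi(x_1),\sigma\rangle,
\]
with a constant $C$ that does not depend on $\psi$. Taking $\psi=\Psi_1^*$ shows that $C\langle x_1,\delta\rangle=\ell\kappa$.
\end{proof}

For $\xi\in\pi_2(N)$, let $\bar\xi\in U^*$ be evaluation on $\xi$. These functionals form a lattice in $U^*$, and we fix $\gamma\in\pi_2(N)$ such that $\bar\gamma$ is primitive in this lattice. Whitehead products are dual to the quadratic part of the differential \cite[\S13(e)]{FHT}. So a relation $\sum n_i[\xi_i,\eta_i]=0$ in $\pi_3(N)$ implies that $\sum n_i\bar\xi_i\bar\eta_i\in\Sym^2U^*$ annihilates $R$. The annihilator of $R$ is spanned by a form of rank six. Thus
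\begin{equation}\label{eq.whitehead}
\sum n_i[\xi_i,\eta_i]=0\ \ \text{and}\ \ \mathrm{rank}\Bigl(\sum n_i\bar\xi_i\bar\eta_i\Bigr)<6\quad\Longrightarrow\quad\sum n_i\bar\xi_i\bar\eta_i=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{universalsc}]
For $0\le r<\ell$, Lemma \ref{l:quadratic} gives a system $\cQ_r$ in variables $m_0,\dots,m_k$ such that
\[
\{m\in\Z\ |\ m\ell+r\in A\}=\{m_1\ |\ (m_0,\dots,m_k)\ \text{is a solution of}\ \cQ_r\}.
\]
Form the wedge of $X'$ with $2$-spheres $\xi_1,\dots,\xi_k,\eta_1,\dots,\eta_k$, put $\xi_0=\gamma$, and attach $4$-cells along
\begin{equation}\label{eq.cells}
[\xi_i,\xi_i]-[\gamma,\eta_i]\quad(i\ge1),\qquad\sum_{i,j}q_{ij}[\xi_i,\xi_j]\quad(q\in\cQ_r),\qquad[\sigma,\gamma]-[\delta,\xi_1].
\end{equation}
Call the result $X_r$, and let $\alpha_r=[Z\times S^1]+r[N]\in H_{110}(X_r;\Z)$. Put $X=\prod_rX_r$ and $\alpha=\sum_r\alpha_r\in H_{110}(X;\Z)$.

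The class $\alpha$ is represented by a disjoint union of smooth manifolds, which we map to $X\times BSO$ using their stable normal bundles. Surgery below the middle dimension \cite{Kr} gives a manifold $M$ with a $55$-connected map $M\to X\times BSO$, whose projection to $X$ sends $[M]$ to $\alpha$. In particular, $M$ is simply connected.

\medskip
\noindent{\bf Claim 1:} $A\subseteq D(M,N)$.

Let $(m_i)$ be a solution of $\cQ_r$. Extend $\Psi_{m_1}$ over the spheres by $\xi_i\mapsto m_i\gamma$ and $\eta_i\mapsto m_i^2\gamma$. All the classes (\ref{eq.cells}) are sent to zero, so the map extends over $X_r$. The composition $M\to X\to X_r\to N$ has degree $m_1\ell+r$.

\medskip
\noindent{\bf Claim 2:} $D(M,N)\subseteq A$.

Let $f\colon M\to N$ have degree $d\ne0$. The rationalisation $N_\Q$ has no homotopy groups above degree $53$. So $M\to N\to N_\Q$ extends over $X\times BSO$, and we let $\Phi\colon X\to N_\Q$ be the restriction of the extension. Since $\omega=w^{55}$ and $H^2(BSO)=0$, we have
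\[
d\kappa=\sum_r\langle\Phi^*\omega,\alpha_r\rangle.
\]
The $4$-skeleton of $X$ lifts to $M$ up to homotopy, so on this skeleton $\Phi$ comes from a map to $N$. For $\xi\in\pi_2(X)$, write $\xi'=\overline{\Phi_*\xi}$, an element of our lattice in $U^*$. Let $h_r$ be the restriction of $\Phi$ to the copy of $N$ in $X_r$.

Suppose that $h_r^*a=0$ for some non-zero $a\in H^2(N)$. Then the pull-back of $\Phi^*a$ to the copy of $Z\times S^1$ in $X_r$ is divisible by $[S^1]^*$, so its square is zero. As $a^2\ne0$, Poincar\'e duality shows that $\omega$ is a multiple of $a^2$. Hence $\langle\Phi^*\omega,\alpha_r\rangle=0$.

Otherwise Lemma \ref{l:rigid} applies to $h_r$. Then $h_r^*$ has determinant $\pm1$ on $H^2(N)$ and preserves $U$, so $h_r$ induces an automorphism of the lattice in $U^*$. Hence $\gamma'$ is primitive, where $\gamma$ is taken in $X_r$. This cannot happen for two values of $r$: the two copies of $\gamma$ have zero Whitehead product in $X$, which would contradict (\ref{eq.whitehead}). So it happens for exactly one $r$, and $d\kappa=\langle\Phi^*\omega,\alpha_r\rangle$.

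For this $r$, apply (\ref{eq.whitehead}) to the three families (\ref{eq.cells}) in turn. The first gives $(\xi_i')^2=\gamma'\eta_i'$ in a polynomial ring. So $\xi_i'=m_i\gamma'$, where $m_i\in\Z$ because $\gamma'$ is primitive, and $m_0=1$. The second shows that $(m_i)$ is a solution of $\cQ_r$. The third gives $\sigma'=m_1\delta'$.

Let $\psi=(\Phi|_{X'})^*\circ(h_r^*)^{-1}$ and $x=(h_r^*)^{-1}x_1\in U$. Then
\[
\langle\psi(x_1),\sigma\rangle=\sigma'(x)=m_1\delta'(x)=m_1\langle x_1,\delta\rangle.
\]
Since $h_r^*\omega=\omega$, Lemma \ref{l:sigma} yields $\langle\Phi^*\omega,\alpha_r\rangle=(m_1\ell+r)\kappa$. Thus $d=m_1\ell+r\in A$.
\end{proof}

\section{Realisability of square-free integers in dimension three}

Let $K$ be the Heisenberg manifold, that is, the circle bundle over $T^2$ with Euler number one. Theorem \ref{main3} is a consequence of the following statement.

\begin{thm}\label{heisenberg}
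For every recursively enumerable $A\subseteq\Z$, there is a $3$-manifold $M$ such that $A\subseteq D(M,K)$ and every square-free element of $D(M,K)$ lies in $A$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main3} from Theorem \ref{heisenberg}]
The first assertion is immediate. For the second, let $A$ consist of the primes whose indices lie in a recursively enumerable set which is not recursive.
\end{proof}

In this section, homology and cohomology have integer coefficients. A pair $a,b\in H^1(Y)$ determines a map $Y\to T^2$ up to homotopy, and this map lifts to $K$ if and only if $a\cup b=0$. We say that such a lift \emph{lies over} $(a,b)$. The next lemma is analogous to the crossing change formula for the Sato--Levine invariant.

\begin{lem}\label{l:surgery}
Let $Y$ be a $3$-manifold with $H_1(Y)$ torsion-free. Let $S_1,\dots,S_l\subset Y$ be disjoint once-punctured tori, with symplectic bases $\mu_i,\nu_i$ of $H_1(S_i)$. Let $Y'$ be obtained by surgery on the curves $\partial S_i$ with coefficients $\epsilon_i=\pm1$. Then $H^1(Y')=H^1(Y)$ canonically, and $a\cup b$ vanishes in $Y'$ if and only if it vanishes in $Y$. If $f\colon Y\to K$ and $f'\colon Y'\to K$ lie over $(a,b)$, then
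\[
\deg(f')-\deg(f)=\pm\sum_i\epsilon_i\bigl(a(\mu_i)b(\nu_i)-b(\mu_i)a(\nu_i)\bigr)^2,
\]
where the sign depends only on orientation conventions.
\end{lem}

\begin{proof}
Let $W$ be the trace of the surgeries, and $T_i\subset W$ the torus obtained by capping off $S_i$. Then $H_1(W)=H_1(Y)$ and $H_2(W)=H_2(Y)\oplus\bigoplus_i\Z[T_i]$. We have $T_i\cdot T_j=\epsilon_i\delta_{ij}$, and $H_2(Y)$ is the radical of the intersection form.

The map $H_2(W)\to H_2(W,Y')\cong\Z^l$ records the intersection numbers with the $T_i$, so it is onto and its kernel is the radical. It follows that $H_1(Y')=H_1(W)$, and that $H_2(Y')$ and $H_2(Y)$ have the same image in $H_2(W)$. As $H_1$ is torsion-free, this proves the assertions about cohomology.

Let $\Delta\to T^2$ be the disc bundle with boundary $K$. The maps $f$ and $f'$ extend to a map $(W,\partial W)\to(\Delta,K)$ lying over $(a,b)$, and its degree is $\deg(f')-\deg(f)$. The square of the Thom class generates $H^4(\Delta,K)$. So this degree is $\pm y\cdot y$, where $y\in H_2(W)$ is Poincar\'e dual to the pull-back of the Thom class. Finally, $y\cdot T_i=\pm\langle a\cup b,[T_i]\rangle$, and hence $y\cdot y=\sum_i\epsilon_i\langle a\cup b,[T_i]\rangle^2$.
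\end{proof}

In particular, taking $l=0$, the degree of a map $Y\to K$ depends only on $(a,b)$. We next construct a manifold which carries prescribed equations but does not dominate $K$.

\begin{lem}\label{l:base}
Let $r_1,\dots,r_l$ be alternating bilinear forms on a free abelian group $U$ of finite rank at least three. There is a $3$-manifold $Y$ with $H_1(Y)$ torsion-free, such that $H^1(Y)$ contains $U$ as a direct summand, with a projection $a\mapsto\bar a$, and the following hold:
\begin{itemize}
\item[(i)] If $a,b\in U$ and $r_j(a,b)=0$ for all $j$, then $a\cup b=0$.
\item[(ii)] If $a\cup b=0$ and $\bar a,\bar b$ are linearly independent, then $r_j(\bar a,\bar b)=0$ for all $j$.
\item[(iii)] $D(Y,K)=\{0\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $U'$ be free abelian with basis $e_1,\dots,e_l$. Choose a surface $\Sigma$ with
\[
H^1(\Sigma)=(U\oplus U')\oplus(U^*\oplus U'^*),
\]
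where the intersection form $\Omega$ is the standard symplectic form of this decomposition. Consider the alternating $3$-form $\theta=\sum_jr_j\wedge e_j^*$ on $H^1(\Sigma)$, where $r_j$ is evaluated on the $U$-components and $e_j^*$ on the $U'$-components.

Let $\iota$ be a hyperelliptic involution of $\Sigma$, with a fixed point $*$. If a diffeomorphism $\phi$ of $(\Sigma,*)$ acts trivially on homology, its mapping torus $Y_\phi$ has torsion-free homology, and the section through $*$ gives a splitting $H^1(Y_\phi)=H^1(\Sigma)\oplus\Z t$. The triple cup product of $Y_\phi$ is $\tau(\phi)\pm t^*\wedge\Omega$, where $t^*$ is the coefficient of $t$ and $\tau(\phi)\in\Lambda^3H_1(\Sigma)$. Johnson \cite{Jo1,Jo2} proved that $\tau$ is a surjective homomorphism, equivariant for conjugation by mapping classes of $(\Sigma,*)$.

Choose $\psi$ with $\tau(\psi)=\theta$, and let $\phi=\psi\iota\psi^{-1}\iota$ and $Y=Y_\phi$. Since $\iota$ acts as $-1$ on homology, $\tau(\phi)=2\theta$. Also, $a\cup b=0$ if and only if $(2\theta\pm t^*\wedge\Omega)(a,b,c)=0$ for all $c\in H^1(Y)$. This gives (i) at once. For (ii), testing with $c\in U^*$ gives $t^*(a)\bar b=t^*(b)\bar a$, so $t^*(a)=t^*(b)=0$. Testing with $c=e_j$ then gives $2r_j(\bar a,\bar b)=0$.

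For (iii), note that $\iota\phi\iota=\phi^{-1}$. So $(y,s)\mapsto(\iota y,-s)$ defines an orientation-reversing diffeomorphism of $Y$, which acts as $-1$ on $H^1(Y)$. The map $-\mathrm{id}$ of $T^2$ lifts to a bundle automorphism of $K$, of degree one. Composing $f\colon Y\to K$ with these two maps gives a map of degree $-\deg(f)$ over the same pair $(a,b)$. Hence $\deg(f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heisenberg}]
The polynomial $p=x_1^2+x_2^2-x_3^2$ represents every integer. Let $k$ and $\cQ$ be given by Lemma \ref{l:quadratic}, and let $U=\Z^{k+1}\oplus\Z^{k+1}$. For $a=(a_i;a_i')$ and $b=(b_i;b_i')$ in $U$, put $P_{ij}=a_ib_j'-b_ia_j'$. Let $Y$ be given by Lemma \ref{l:base} for the alternating forms
\begin{equation}\label{eq.forms}
a_ib_j-a_jb_i,\qquad P_{ij}-P_{ji},\qquad\sum_{i,j}q_{ij}P_{ij}\quad(q\in\cQ).
\end{equation}
By thickening embedded figure-eight graphs, choose disjoint once-punctured tori $S_1,S_2,S_3$ in $Y$ such that $\mu_i$ and $\nu_i$ evaluate on each $a\in H^1(Y)$ as the coordinates $a_0$ and $a_i'$ of $\bar a$. Let $M$ be obtained by surgery on their boundaries. By Lemmas \ref{l:surgery} and \ref{l:base}(iii), we can choose the coefficients so that
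\[
D(M,K)=\{P_{01}^2+P_{02}^2-P_{03}^2\ |\ a,b\in H^1(Y),\ a\cup b=0\},
\]
where $P$ is computed from $\bar a$ and $\bar b$.

If $x$ is a solution of $\cQ$, take $a=(x;0)$ and $b=(0;x)$. Then $P_{ij}=x_ix_j$, and all the forms (\ref{eq.forms}) vanish. By Lemma \ref{l:base}(i), $p(x)\in D(M,K)$. Thus $A\subseteq D(M,K)$.

Conversely, suppose that $(a,b)$ gives a square-free degree $d$. Then $P\ne0$, so $\bar a$ and $\bar b$ are independent, and the forms (\ref{eq.forms}) vanish by Lemma \ref{l:base}(ii). The vectors $(a_i,b_i)\in\Z^2$ are therefore pairwise proportional, and $P$ is a symmetric integer matrix of rank one. Hence $P_{ij}=cx_ix_j$ for a non-zero integer $c$ and a primitive vector $x\in\Z^{k+1}$, and $q(x)=0$ for all $q\in\cQ$. Since $d=(cx_0)^2p(x)$ is square-free, $cx_0=\pm1$. So one of $\pm x$ is a solution of $\cQ$, and $d=p(x)\in A$.
\end{proof}

\begin{rem}
The target $K$ cannot realise all recursively enumerable sets containing zero. Indeed, $K$ has self-maps of degree $m^2$ for every $m$, so $D(M,K)$ is closed under multiplication by squares.
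\end{rem}

\end{document}
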